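\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pr}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{curl}
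\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Finite-time Singularity Formation from Gevrey Data for the axi-symmetric $3D$ Euler Equations on Arbitrary Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that there is a finite $s$ such that, in every axi-symmetric domain, some compactly supported pure-swirl velocity of Gevrey class $s$ generates a finite-energy solution of the unforced $3D$ Euler equations which becomes singular in finite time. The domain may be $\R^3$, or any of the domains $\{(1+\epsilon|z|)^2< x^2+y^2\}$ in which Elgindi and Jeong found singularities from Lipschitz data. The vorticity stays inside a solid torus prescribed in advance. To our knowledge, interior singularities were previously known only from data of class $C^\infty$ or less. The proof is a cascade of short waves, added three at a time, in which each wave is amplified by the exponential of a fixed power of its frequency.
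\end{abstract}

\tableofcontents

\section{Introduction}

Whether an ideal fluid can form a singularity may depend on how regular it is to begin with, and on the shape of its container. Finite-energy singularities have been found from Lipschitz data in domains with corners, from $C^{1,\alpha}$ data in the whole space, and very recently from $C^\infty$ data. In this paper we pass to a Gevrey class, and we remove all conditions on the container other than axial symmetry.

\subsection{The $3D$ Euler Equations}

Let $\Omega\subset\R^3$ be open. We consider
\begin{equation}\label{eq:euler}
\pr_tu+u\cdot\nabla u+\nabla p=0,\qquad u(t)\in L^2_\sigma(\Omega),
\end{equation}
where $L^2_\sigma(\Omega)$ is the $L^2$-closure of the smooth, compactly supported, divergence-free fields. Membership in this space encodes finite energy, incompressibility and the no-penetration condition. The vorticity is $\omega=\nabla\times u$. By \cite{BKM}, a smooth solution on $\R^3$ breaks down at time $T$ exactly when $\int_0^T\|\omega\|_{L^\infty}dt=\infty$.

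A compactly supported function is of \emph{Gevrey class} $G^s$ if $|\pr^\alpha f|\le C^{|\alpha|+1}(|\alpha|!)^s$ for some $C$ and all $\alpha$. These classes fill the scale between analytic functions ($s=1$) and $C^\infty$.

\medskip
\noindent{\bf Gevrey Regularity Problem:} \emph{Can a solution of \eqref{eq:euler} with compactly supported Gevrey data become singular in finite time, without help from a boundary?}
\medskip

\noindent We answer this in the affirmative.

\subsection{Previous Works}

\subsubsection{Data of limited regularity}
Elgindi and Jeong \cite{EJ} proved blow-up of finite-energy axi-symmetric solutions in $\Omega^{3D}_\epsilon=\{(1+\epsilon|z|)^2<x^2+y^2\}$ for every $\epsilon>0$. Their data are Lipschitz, and the singularity forms on the edge of the domain. Elgindi \cite{E} obtained blow-up on $\R^3$ from $C^{1,\alpha}$ data for small $\alpha$; the range $\alpha<1/3$ is reached in \cite{Sh,SWZZ}. Elgindi and Pasqualotto \cite{EP} used the centrifugal instability to produce $C^{1,\alpha}$ singularities away from the axis.

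\subsubsection{Smooth data}
Chen and Hou \cite{CH} gave a computer-assisted proof of stable blow-up from smooth data on the wall of a periodic cylinder. Interior singularities from $C^\infty$ data were constructed in 2026, on $\R^3$ by OpenAI \cite{OA} (see also \cite{Z}) and on $\mathbb T^3$ by Alp\"oge, Buckmaster and Coiculescu \cite{ABC}. The latter authors point out that their datum lies outside every Gevrey class.

The works closest to ours are the axi-symmetric constructions of Shao, Wei and Zhang \cite{SWZ} on $\R^3$, and of Bang, Cheskidov and Hou \cite{BCH} between two periodic coaxial cylinders. Both give $C^\infty$ data, which may be pure swirl. For the forced Navier--Stokes equations, Lei and Ren \cite{LR} recently improved the regularity of the force from $C^\infty$ to Gevrey.

\subsection{Cascades of Short Waves}

Our proof owes much to these works. The cascade of layers goes back to C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CM,CMZ}, and the amplitude equations to \cite{CC,LH}. The correction of errors by an endpoint problem, which is coercive under a one-sided bound on the pressure Hessian (compare \cite{Br}), and the one-sided wave profiles which preserve that bound, come from \cite{OA}; see also \cite{ABC}. The mixed endpoint conditions we use appear in \cite{SWZ,BCH}. As in \cite{ABC}, we cut the waves off in time, separate means from oscillations, and pass the residual on to the next step. Exponentially small errors are obtained by a finite iteration in the manner of \cite{Ne}.

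Two ingredients are added here, and they are what produces Gevrey data.
\begin{itemize}
\item \emph{Bringing a wave to rest without a force.} In \cite{AB}, an external force returns both the vorticity and the tilt of a wave to zero. In the unforced constructions \cite{CHX,SWZ,BCH} the vorticity returns to zero while a small tilt remains. We show that two auxiliary waves can make both quantities vanish at the same instant (Proposition \ref{prop:ode}).
\item \emph{An exponentially weighted inverse.} We invert the linearized equation, with polynomial loss, in a space of functions which are exponentially small at $t=0$ (Lemma \ref{lem:weight}). A different combination of a forward problem with the endpoint problem is used in \cite[\S3.4]{BCH}.
\end{itemize}
In addition, we work with the stream function, so that the domain enters only through one Hilbert space.

\subsection{Main Results}

We use cylindrical coordinates $(r,\theta,z)$ and call a set axi-symmetric if it is invariant under rotations about the $z$-axis.

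\begin{maintheorem}[Singularity formation from Gevrey data]\label{thm:main}
There is an absolute constant $s<\infty$ with the following property. Let $\mathcal O\subset\Omega\subset\R^3$ be any non-empty axi-symmetric open sets. Then there are $T_*\in(0,\infty)$ and an axi-symmetric solution
\[
u\in C^1([0,T_*);L^2_\sigma(\Omega))\cap C^\infty([0,T_*)\times\Omega)
\]
of \eqref{eq:euler} such that:
\begin{enumerate}
\item[(i)] $u(0)=u_0^\theta e_\theta$ is of class $G^s$ and compactly supported in $\mathcal O$;
\item[(ii)] $u^\theta(t)$ and $\omega(t)$ are supported in a fixed compact subset of $\mathcal O\cap\{r>0\}$;
\item[(iii)] $\displaystyle\lim_{t\to T_*}\|\omega(t)\|_{L^\infty}=\infty$ and $\displaystyle\int_0^{T_*}\|\omega(t)\|_{L^\infty}^{1/2}\,dt=\infty$, and the same holds for $\nabla u^\theta$.
\end{enumerate}
\end{maintheorem}

On $\R^3$, a divergence-free $L^2$ field with smooth compactly supported curl lies in every Sobolev space. Thus $u$ is the unique classical solution, and we obtain:

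\begin{corollary}
There is a compactly supported, divergence-free $u_0\in G^s(\R^3)$ whose classical solution to the $3D$ Euler equations has a finite lifespan.
\end{corollary}

\begin{remark}\leavevmode
\begin{itemize}
\item Apply Theorem \ref{thm:main} to $\Omega^{3D}_\epsilon\cap\{z>0\}$ and reflect in $z$. This gives the blow-up theorem of \cite[Theorem B]{EJ} with Gevrey data in place of Lipschitz data, and for all $\epsilon\ge0$.
\item In a smooth bounded domain, $u$ is smooth up to the boundary for $t<T_*$, by elliptic regularity.
\item By the symmetry $u\mapsto\lambda u(\lambda t,\cdot)$, the datum may be taken arbitrarily small in $G^s$.
\item The index $s$ is large and we have not computed it. We do not reach every $s>1$, nor analytic data; see Section \ref{sec:further}. No stability is claimed.
\end{itemize}
\end{remark}

\subsection*{Organization of the paper}
Section \ref{sec:prelim} fixes the framework and Section \ref{sec:heur} explains the mechanism informally. The amplitude equations are analyzed in Section \ref{sec:ode} and the linearized equation in Section \ref{sec:linear}. In Section \ref{sec:wave} we add one wave to an approximate solution. Theorem \ref{thm:main} is proved in Section \ref{sec:blowup}.

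\section{Preliminaries}\label{sec:prelim}

\subsection{The stream function}

Write $x=(x_1,x_2)=(z,r)$, and let $D\subset\{r>0\}$ be the meridian cross-section of $\Omega$. Put $x^\perp=(-x_2,x_1)$, $\curl Z=\pr_1Z_2-\pr_2Z_1$, $d\mu=r\,dx$, and
\[
V_\psi=r^{-1}\nabla^\perp\psi,\qquad \{f,g\}=V_f\cdot\nabla g,\qquad \cL\psi=r^{-1}\curl V_\psi,\qquad h=-\frac1{2r^2}.
\]
The flow of $V_\psi$ preserves $\mu$ and the bracket.

Let $H$ be the completion of $\{\psi\in C_c^\infty(\{r>0\}):\supp\nabla\psi\subset D\}$ in the norm $\|V_\psi\|_{L^2(\mu)}$. Hardy's inequality $\int\psi^2r^{-3}dx\le\int|\pr_r\psi|^2r^{-1}dx$ shows that $H\subset H^1_{loc}$. The fields $V_\psi$ with $\psi\in H$ are exactly the axi-symmetric swirl-free elements of $L^2_\sigma(\Omega)$, since the stream function of a smooth field is $O(r^2)$ at the axis and can be cut off there. We identify a compactly supported $f$ with the element $\chi\mapsto\int f\chi\,d\mu$ of $H^*$, and $r^{-1}\curl Z$ with $\chi\mapsto-\int Z\cdot V_\chi\,d\mu$. Then $\cL:H\to H^*$ is an isomorphism.

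With $\Gamma=ru^\theta$, the axi-symmetric Euler equations are
\begin{equation}\label{eq:axi}
\pr_t\Gamma+\{\psi,\Gamma\}=0,\qquad \pr_tq+\{\psi,q\}=\{\Gamma^2,h\},\qquad q=\cL\psi.
\end{equation}
It suffices to solve \eqref{eq:axi} with $\psi\in C^1_tH$ and with $\Gamma,q$ smooth and compactly supported in $D$. Indeed, $u=V_\psi+r^{-1}\Gamma e_\theta$ then lies in $L^2_\sigma(\Omega)$ and is harmonic off the supports of $\Gamma$ and $q$. Moreover, \eqref{eq:axi} says that $\pr_tu+\omega\times u$ is orthogonal to $L^2_\sigma(\Omega)$, hence a gradient.

After a dilation, we may fix a point $a_*$ such that the discs $B_j=\{|x-a_*|<j\}$ have $\overline B_5$ inside the cross-section of $\mathcal O$. We fix a cut-off $\kappa\in G^2$ supported in $B_3$ with $\kappa=1$ on $B_2$.

\subsection{Gevrey norms}

For $0<\rho\le1$ let
\[
\|f\|_\rho=\sum_\alpha\frac{\rho^{|\alpha|}}{(\alpha!)^2}\sup|\pr^\alpha f|.
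\]
No time derivatives are taken. The supremum is over $B_4$, over time, and over the phase variable when there is one, unless stated otherwise. The same notation is used for functions with values in a Banach space.

Given a large parameter $P$, we call $f$ \emph{controlled} if $\|f\|_{P^{-C}}\le P^C$. Here and below, exponents $C$ are absolute and may change from line to line. The threshold for ``large'' may depend on $D$ and $a_*$. We use three standard facts.
\begin{enumerate}
\item[(G1)] $\|fg\|_\rho\le\|f\|_\rho\|g\|_\rho$, and $\|\nabla f\|_{\rho'}\le C(\rho-\rho')^{-2}\|f\|_\rho$ for $\rho'<\rho$.
\item[(G2)] If $\Phi$ is controlled, then $\|f\circ\Phi\|_{P^{-C}}\le C\|f\|_{1/P}$. If $\Phi$ is also a diffeomorphism with $|(\nabla\Phi)^{-1}|\le P^C$, then $\Phi^{-1}$ is controlled. The pointwise inverse of a controlled operator-valued function is controlled if it is bounded by $P^C$.
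\item[(G3)] If a compactly supported vector field $W$, continuous in $t\in[0,1]$, has $\|W\|_\rho\le\rho$, then its flow satisfies $\|\Phi-\mathrm{id}\|_{\rho/C}\le C\|W\|_\rho$.
\end{enumerate}
Fact (G1) is immediate from the definition. After a dilation, (G2) and (G3) are the stability of bounded sets of $G^2$ under composition, inversion and flows \cite{K1,K2,Ro}.

\subsection{Approximate solutions}

Let $T\le1/10$ and $\Gamma_0\in C_c^\infty(D)$. Let $\psi\in C^1([0,T];H)$ be smooth in space on $B_4$, with $\psi(0)=0$. Let $X(t,a)$ be the flow of $v=V_{\kappa\psi}$, and set $\Gamma=\Gamma_0\circ X^{-1}$, $Q=(\cL\psi)\circ X$, $F=\nabla_aX$, and
\[
M=\dot FF^{-1}=(\nabla v)\circ X,\qquad G=(r^{-3}\nabla\Gamma^2)\circ X,\qquad \Pi=e_2\otimes G-\dot M-M^2.
\]
Dots denote time derivatives at fixed label $a$. For an exact solution, $\Pi$ is the pressure Hessian plus $3\Gamma^2r^{-4}e_2\otimes e_2$ wherever $\kappa=1$. Inequalities such as $\Pi\le\Lambda$ refer to quadratic forms.

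\begin{definition}
For $\frac12\le\Lambda\le1$, the pair $(\psi,\Gamma_0)$ is a \emph{$\Lambda$-admissible approximate solution} if $\Gamma_0$ and $Q$ are supported in $\overline B_\Lambda$, if $|v|\le\Lambda$ and $\Pi\le\Lambda$ everywhere, and if $|M|\le\Lambda$ for $a\notin B_1$. Its \emph{residual} is
\[
\cR=\dot Q-\{\Gamma_0^2,h\circ X\}.
\]
It has \emph{size $K$} if $\|\psi\|_{1/K}+\|\pr_t\psi\|_{1/K}+\|\Gamma_0\|_{1/K}+\|X\|_{1/K}\le K$.
\end{definition}

The flow is the identity outside $B_3$ and maps $\overline B_1$ into $B_2$, where $v=V_\psi$. Hence the first equation in \eqref{eq:axi} holds exactly, and $\cR\circ X^{-1}$ is the error in the second. Since $\det F=a_2/X_2$, the functions $X^{-1},F^{\pm1},\dot F,\ddot F,Q,G$ are all controlled by the size.

\subsection{Waves}

Let $M(t),G(t)$ be given; in practice they are the values at the label $a_*$. A \emph{wave} on $(M,G)$ consists of a scalar $y(t)$ and non-zero vectors $b(t),\xi(t)$ with
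\[
\dot b=Mb,\qquad \dot\xi=-M^T\xi,\qquad b\cdot\xi=0.
\]
It is \emph{exact} if
\begin{equation}\label{eq:ell}
\ell y:=\frac{d}{dt}\big(|b|^2\dot y\big)+(b\cdot G)\,b_2\,y=0.
\end{equation}
Its \emph{increments} are
\[
M^\sharp=\dot y\,b\otimes\xi,\qquad G^\sharp=-y\,(b\cdot G)\,\xi,\qquad \Pi^\sharp=-\big(\ddot y\,b+2\dot y\,Mb+y\,(b\cdot G)\,e_2\big)\otimes\xi.
\]
Since $(b\otimes\xi)^2=0$, adding $m(M^\sharp,G^\sharp)$ to $(M,G)$, for a constant $m$, adds exactly $m\Pi^\sharp$ to $\Pi$. The scalar product of $b$ with the bracket in $\Pi^\sharp$ is $\ell y$. For an exact wave this bracket is therefore parallel to $\xi$, so
\begin{equation}\label{eq:sign}
\Pi^\sharp\le0\quad\text{whenever}\quad 2\dot y\,\xi\cdot Mb+y\,(b\cdot G)\,\xi_2\ge0.
\end{equation}

\section{A heuristic blow-up proof}\label{sec:heur}

This section is informal and is not used in the proofs. Suppose that $M\approx0$ and $G\approx-\sigma^{-2}\nu^2e_2$ during a time $E/\nu$, where $\sigma$ is a small constant. This is a fluid nearly at rest in the meridian plane and unstable in the sense of Rayleigh. By \eqref{eq:ell}, a wave with $b=(1,\pm\sigma)$ grows like $e^{\nu t}$, so it may start with amplitude $e^{-E}$. Its frequency must exceed a power of the size $K$ of the background. The sum of all the waves will be of Gevrey class if $E$ is at least a fixed power of $K$.

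There are two obstacles. First, a wave which multiplies $G$ by $K$ raises the instability rate to $\sqrt K\nu$, but in general it also creates a shear $M^\sharp$ of the much larger size $K\nu$. Now $M^\sharp$ is proportional to $\dot y$, and the derivative of $|b|^2\dot y$ is proportional to $b_2$. If $\dot y$ and $b_2$ vanish at the same time $t_*$, then $|M^\sharp|\lesssim K\nu^3(t-t_*)^2$. This is negligible during a number of new e-folding times which is a power of $K$, so the original situation is recovered at a higher level.

Second, each wave drives a mean flow which is only polynomially small. Solved forward in time, the mean flow may excite the fastest instabilities of the background. Solved by the endpoint problem, it changes the initial data by a polynomially small amount, which is too large for a Gevrey class. However, the background is almost stationary while the wave grows. We can therefore solve forward for the slowly growing modes and backward for the rapidly growing ones, and use the endpoint problem only for an exponentially small remainder.

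\section{Analysis of the amplitude equations}\label{sec:ode}

In this section time is denoted by $\tau\in[-E,0]$ and its derivative by a prime.

\begin{proposition}\label{prop:ode}
There are absolute constants $\sigma\in(0,1)$ and $C_*$ with the following property. Let $E$ be large, let $e^{-E/2}\le\delta\le E^{-10}$, and let $(M_0,G_0)$ be continuous with
\[
|M_0|+|G_0+\sigma^{-2}e_2|\le E^{-10}.
\]
One can choose successively, for $j=1,2,3$, an exact wave on $(M_{j-1},G_{j-1})$ so that (a) and (b) below hold. Here, once the $j$th wave is chosen $(j=1,2)$, the pair $(M_j,G_j)$ may be any continuous pair within $\delta$ of $(M_{j-1}+M^\sharp,G_{j-1}+G^\sharp)$.
\begin{enumerate}
\item[(a)] Each wave satisfies $\Pi^\sharp\le0$ and
\[
C_*^{-1}\le|b|,\,|\xi|,\,|b\cdot G_{j-1}|\le C_*,\qquad |y|+|y'|+|y''|\le C_*e^{0.9\tau}.
\]
\item[(b)] At some $\tau_*\in[-C_*,0]$ the third wave satisfies
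\[
|y'|+|b_2|\le C_*E\delta,\qquad G^\sharp\cdot e_2\le-C_*^{-1}.
\]
\end{enumerate}
\end{proposition}

Equation \eqref{eq:ell} has the form $(\sA y')'=\sB y$. Fix $L$ and $C_0$, and let $L<E\le\infty$. Consider continuous coefficients with $\sA\ge\frac12$ and $\sA+|\sB|\le C_0$, such that $|\sA-1|,|\sB-1|\le10^{-2}$ for $\tau\le-L$. Call a solution \emph{growing} if it is positive and $\sA y'/y\in[0.98,1.02]$ for $\tau\le-L$. In particular $y'/y\ge0.9$ there.

\begin{lemma}\label{lem:riccati}
Growing solutions exist, and for finite $E$ a positive multiple of the solution with $\sA y'=y=1$ at $-E$ is one. If two pairs of coefficients differ by at most $\delta$ on $[-E,0]$, then growing solutions normalized by $y(-L)=1$ differ by at most $C(\delta+e^{-E/2})$ in $C^1([-E,0])$, with $C=C(L,C_0)$.
\end{lemma}

\begin{proof}
The quotient $\varpi=\sA y'/y$ solves $\varpi'=\sB-\varpi^2/\sA$, and $[0.98,1.02]$ is forward invariant for $\tau\le-L$. This gives existence, by a limit if $E=\infty$. The difference of two such quotients is damped at rate $(\varpi+\tilde\varpi)/\sA\ge1$, so it is at most $C\delta+e^{-(\tau+E)}$. Integrating from $-L$, we find that for $\tau\le-L$ the solutions and their derivatives differ by at most $Ce^{0.9\tau}\big(\delta(1+|\tau|)+e^{-(\tau+E)}\big)$. On $[-L,0]$ use Gronwall's inequality.
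\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ode}]
\emph{Step 1: The model.} Put $x=e^\tau$ and
\[
Y(x)=\frac{x(3+x)}{3(1+x)^2}.
\]
Direct differentiation gives
\begin{equation}\label{eq:Y}
(1+x)^2\,\pr_\tau Y=\frac{x(3-x)}{3(1+x)},\qquad \pr_\tau\big((1+x)^2\,\pr_\tau Y\big)=(1-x)Y.
\end{equation}
Consider on $(-\infty,0]$ the three equations $(\sA_jy_j')'=\sB_jy_j$ with
\begin{equation}\label{eq:model}
\begin{aligned}
\sA_1&=1, & \sA_2&=(1+y_1)^2, & \sA_3&=\big(1+y_2(1+y_1)\big)^2,\\
\sB_1&=1, & \sB_2&=1-y_1, & \sB_3&=1-y_2(1-y_1).
\end{aligned}
\end{equation}
Take $y_1=x$ and $y_2=\lambda Y(x)$ with $\lambda\ge0$, and let $y_3$ be growing. For $\lambda=0$ we have $y_3'>0$. As $\lambda\to\infty$, in the variable $\tilde x=\lambda x\le4$, the pair $(\sA_3,\sB_3)$ converges uniformly to $((1+\tilde x)^2,1-\tilde x)$. By Lemma \ref{lem:riccati}, translated in time, the normalized $y_3$ converges in $C^1$ to a positive multiple of $Y(\tilde x)$. By \eqref{eq:Y}, this function is strictly decreasing at $\tilde x=4$.

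We may thus fix $\lambda_1>4$ such that, for $\lambda=\lambda_1$, we have $y_3'<0$ at $\tau=\log(4/\lambda_1)$. We then fix $L$ with $\lambda_1e^{-L}=10^{-3}$. Note also that $\sB_3(0)=1$ for every $\lambda$.

\medskip
\emph{Step 2: Comparison with the model.} Let $d_\pm=(1,\pm\sigma)$ and $\zeta_\pm=\frac12(1,\mp\sigma^{-1})$, so that $\zeta_\pm\cdot d_\pm=0$ and $\zeta_\pm\cdot d_\mp=1$. At $\tau=-E$, start $(b,\xi)$ from $(d_+,\zeta_+)$ for the first and third waves, and from $(d_-,\zeta_-)$ for the second. Let each $y_j$ be the growing solution with $\sA y'=y$ at $-E$, normalized by
\[
y_1(-L)=e^{-L},\qquad y_2(-L)=\lambda Y(e^{-L}),\qquad y_3(-L)=1,\qquad \lambda\in[0,\lambda_1].
\]
In this proof, $O(\cdot)$ is uniform in $\sigma$, while $o(1)$ tends to zero as $E\to\infty$ for fixed $\sigma$. Both are uniform in $\tau$, in $\lambda$ and in the pairs $(M_j,G_j)$.

We claim that, up to errors $o(1)$,
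\begin{equation}\label{eq:rays}
b^1=d_+,\qquad b^2=d_-+y_1d_+,\qquad b^3=d_++y_2b^2,\qquad
\xi^j=\frac{(-1)^j}{2\sigma}(b^j)^\perp,\qquad b^j\cdot G_{j-1}=\frac{(-1)^j}{\sigma}.
\end{equation}
If $M_0=0$, $G_0=-\sigma^{-2}e_2$ and $\delta=0$, one checks by substitution that these expressions solve the equations for $b$ and $\xi$ and give the stated value of $b^j\cdot G_{j-1}$. For this one uses $\xi^1\cdot b^2=\xi^2\cdot b^3=1$. In general we argue successively in $j$. The preceding amplitudes and their derivatives are $O(e^{0.9\tau})$, so $\int|M_{j-1}|\,d\tau$ is bounded independently of $E$. Gronwall's inequality then gives \eqref{eq:rays} for the $j$th wave. Consequently $\sA=|b^j|^2$ and $\sB=-(b^j\cdot G_{j-1})b^j_2$ are given by \eqref{eq:model} up to $O(\sigma^2)+o(1)$. By Lemma \ref{lem:riccati}, $y_j$ is $O(e^{0.9\tau})$ together with its derivative, and is within $O(\sigma^2)+o(1)$ of the model in $C^1$. This closes the induction.

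\medskip
\emph{Step 3: Choice of $\lambda$.} Let $(M_1,G_1)$ be given. For each $\lambda$, consider the third wave on the pair $(M_1+M^\sharp,G_1+G^\sharp)$, that is, with no error at the second step. The number $\min_{[-L,0]}y_3'$ depends continuously on $\lambda$. For $\sigma$ small and $E$ large, it is positive at $\lambda=0$ and negative at $\lambda_1$. Choose $\lambda>0$ at which it vanishes, and let $\tau_*$ be a point where the minimum is attained. Then $y_3\ge1$ on $[-L,0]$.

We have $\tau_*\neq-L$ because $y_3$ is growing. We have $\tau_*\ne0$ because $(\sA y_3')'=\sB y_3>0$ at $0$, which would force $y_3'<0$ just before. So $\tau_*$ is an interior minimum of $\sA y_3'$. Hence $\sB(\tau_*)=0$, that is, $b^3_2(\tau_*)=0$.

Now allow an error $\delta$ in $(M_2,G_2)$. By Gronwall's inequality and Lemma \ref{lem:riccati}, $b^3$, $y_3$ and $y_3'$ change by at most $C(\sigma)E\delta$. This proves the first part of (b).

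\medskip
\emph{Step 4: Signs.} All three amplitudes are positive and satisfy $|y'|=O(y)$. By \eqref{eq:rays} and the form of $M_1,M_2$, each wave has $b_1\ge\frac12$ and
\[
\xi\cdot Mb=O(1)+o(1),\qquad (b\cdot G)\,\xi_2=\frac{b_1}{2\sigma^2}+o(1).
\]
Fix $\sigma$ small. Then \eqref{eq:sign} gives $\Pi^\sharp\le0$, and the second part of (b) follows as well. The remaining bounds in (a) follow from \eqref{eq:rays} and \eqref{eq:ell}.
\end{proof}

The constants $\sigma$ and $C_*$ are fixed from now on.

\section{Linear Estimates}\label{sec:linear}

Let $(\psi,\Gamma_0)$ be a $\Lambda$-admissible approximate solution. In Lagrangian coordinates $\cL$ becomes $\cL_t\varphi=a_2^{-1}\curl(F^TFV_\varphi)$. The linearized operator is
\begin{equation}\label{eq:A}
\cA\beta=\pr_t(\cL_t\dot\beta)+\{\dot\beta,Q\}+\big\{\{\beta,\Gamma_0^2\},h\circ X\big\}.
\end{equation}
Put $c=X_2Q-(\curl v)\circ X$. This function vanishes on $B_1$, and $|c|\le2|M|\le2$ elsewhere. For a vector field $U$ and $\eta=FU$, define
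\begin{equation}\label{eq:D}
\cD U=F\ddot U+2\dot F\dot U+c\,(F\dot U)^\perp+(G\cdot FU)\,e_2=\ddot\eta+\Pi\eta+c\,(\dot\eta-M\eta)^\perp.
\end{equation}
Then
\begin{equation}\label{eq:AD}
\cA\beta=a_2^{-1}\curl\big(F^T\cD V_\beta\big)\quad\text{in }H^*.
\end{equation}
Indeed, with $U=V_\beta$, the three terms of \eqref{eq:A} are $a_2^{-1}\curl F^T$ applied, respectively, to
\[
F\ddot U+2\dot F\dot U-(M-M^T)F\dot U,\qquad X_2Q\,(F\dot U)^\perp,\qquad (G\cdot FU)\,e_2,
\]
and $(M-M^T)Z=((\curl v)\circ X)\,Z^\perp$ for every vector $Z$.

We treat two cases together. In the first, $\cH=\{V_\beta:\beta\in H\}\subset L^2(\mu)$. In the second, $\cH$ is a line in $\R^2$ and all coefficients are evaluated at $a_*$. Let $\mathbb P$ be the orthogonal projection onto $\cH$. The operator $\mathbb PF^T\cD$ represents $\cA$ in the first case, by \eqref{eq:AD}. In the second it represents $\ell$, since $b\cdot\cD(y\,b(0))=\ell y$.

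\begin{definition}
Let $w:[0,T]\to(0,1]$ be continuous and non-decreasing. The approximate solution \emph{admits the weight $w$ with constant $P$} if, in both cases, there is a linear map $f\mapsto U$ from $C([0,T];\cH)$ to $C^2([0,T];\cH)$ with
\[
\mathbb PF^T\cD U=f,\qquad \dot U(0)=0,\qquad \sup_t\frac{\|U\|+\|\dot U\|+\|\ddot U\|}{w}\le P\sup_t\frac{\|f\|}{w}.
\]
\end{definition}

\subsection{The endpoint problem}

\begin{lemma}\label{lem:endpoint}
An admissible approximate solution of size $K$ admits the weight $1$ with constant $K^C$.
\end{lemma}

\begin{proof}
On $\{U\in H^1(0,T;\cH):U(T)=0\}$ consider the bilinear form
\[
\int_0^T\big(\dot\eta,\dot\eta_1\big)-\big(\Pi\eta+c(\dot\eta-M\eta)^\perp,\eta_1\big)\,dt,\qquad \eta=FU,\quad\eta_1=FU_1.
\]
In $L^2_t$ we have $\|\eta\|\le T\|\dot\eta\|$. Also $\Pi\le1$, $|c|\le2$ and $|c||M|\le2$. On the diagonal the form is thus at least $(1-2T-3T^2)\|\dot\eta\|^2\ge\frac12\|\dot\eta\|^2$.

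The Lax--Milgram lemma gives $U$ for which the form equals $-\int(f,U_1)\,dt$ for all $U_1$, and $\|U\|_{H^1_t}\le K^C\|f\|_{L^2_t}$. This $U$ solves the equation. The natural boundary condition is $\dot U(0)=0$, since $F(0)=I$ and $\dot F(0)=0$. The operator $\mathbb PF^TF$ on $\cH$ has an inverse of norm at most $K^C$. So the equation bounds $\ddot U$, first in $L^2_t$ and then, after integrating from the endpoints, uniformly.
\end{proof}

\subsection{Exponential weights}

\begin{lemma}\label{lem:weight}
Let an admissible approximate solution have size $K$. Let $E$ be large, $E/T\le\nu\le K$, and $\tau=\nu(t-T)$. Suppose that, for some measurable $m:D\to[-1,1]$,
\begin{equation}\label{eq:almost}
\nu^{-1}|M|+|\nu^{-2}G+\sigma^{-2}m(a)e_2|\le C_0\big(E^{-10}+e^{\tau/2}\big)\qquad(a\in D,\ -E\le\tau\le0).
\end{equation}
Then the solution admits the weight
\begin{equation}\label{eq:w}
w=\exp\big(\tfrac12\max\{\tau,-E/2\}\big)
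\end{equation}
with constant $K^C$, where $C$ depends only on $C_0$.
\end{lemma}

\begin{proof}
Let $\|f\|\le w$. Let $F_0$ be the value of $F$ at $\tau=-E$. Put $\tilde F=FF_0^{-1}$ and $\tilde U=F_0U$, and let $\tilde{\mathbb P}$ be the projection onto $\tilde\cH=F_0\cH$. With primes denoting $\tau$-derivatives, the equation is equivalent to
\begin{equation}\label{eq:frozen}
\tilde{\mathbb P}\tilde F^T\Big[\tilde F\tilde U''+2\tilde F'\tilde U'+\nu^{-1}c\,(\tilde F\tilde U')^\perp+\nu^{-2}(G\cdot\tilde F\tilde U)e_2\Big]=\nu^{-2}\tilde{\mathbb P}F_0^{-T}f.
\end{equation}

\emph{Step 1: The interval $-E/2\le\tau\le-20\log E$.} Here \eqref{eq:almost} gives $|\tilde F-I|\le CE^{-9}$. The left side of \eqref{eq:frozen} therefore equals $\tilde U''-\mathsf H\tilde U$, up to operators of norm $O(E^{-9})$ applied to $\tilde U,\tilde U',\tilde U''$. The operator
\[
\mathsf H=\sigma^{-2}\,\tilde{\mathbb P}\,m\,e_2\otimes e_2
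\]
is bounded, self-adjoint on $\tilde\cH$, and independent of time. A fundamental solution of $\pr_\tau^2-\lambda$ is
\[
\mathsf k(\tau,\lambda)=
\begin{cases}
\mathbf 1_{\tau>0}\,\lambda^{-1/2}\sinh(\sqrt\lambda\,\tau),&\lambda\le1/4,\\[2pt]
-\tfrac12\lambda^{-1/2}e^{-\sqrt\lambda\,|\tau|},&\lambda>1/4.
\end{cases}
\]
For all real $\lambda$ and $|\tau|\le E$ we have $|\mathsf k|+|\pr_\tau\mathsf k|\le CEe^{\tau/2}$. By the spectral theorem, convolution with $\mathsf k(\cdot,\mathsf H)$ is a right inverse of $\pr_\tau^2-\mathsf H$ on this interval. Its norm from $C^0$ to $C^2$, both weighted by $e^{\tau/2}$, is $O(E^2)$. A Neumann series absorbs the $O(E^{-9})$ terms and solves \eqref{eq:frozen}.

\emph{Step 2: The interval $-20\log E\le\tau\le0$.} By \eqref{eq:almost}, $\tilde F^{\pm1}$ and all coefficients of \eqref{eq:frozen} are bounded in terms of $C_0$. We continue the solution forward. Gronwall's inequality costs a factor $E^C\le K^C$, and $w\ge E^{-10}$ here. We now have a solution $U$ on $-E/2\le\tau\le0$, bounded by $K^Cw$ together with two time derivatives.

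\emph{Step 3: Earlier times.} Let $\chi(\tau)$ vanish for $\tau\le-E/2+\frac12$ and equal $1$ for $\tau\ge-E/2+1$. The error $f-\mathbb PF^T\cD(\chi U)$ vanishes for $\tau\ge-E/2+1$, so it is bounded by $K^Cw(0)$. Lemma \ref{lem:endpoint} removes it with a correction bounded by $K^Cw(0)\le K^Cw(t)$. All three steps are linear in $f$.
\end{proof}

\subsection{Gevrey estimates}

Write $\|f\|_{\rho,w}=\|f/w\|_\rho$.

\begin{lemma}\label{lem:gevrey}
Let a $\Lambda$-admissible approximate solution have size $P$ and admit $w$ with constant $P$. Then $\cA$ has a linear right inverse $R$ with the following properties. If $f$ is supported in $\overline B_\Lambda$ and $\beta=Rf$, then $\dot\beta(0)=0$, the function $\cL_t\dot\beta$ is supported in $\overline B_\Lambda$, and for $\rho'<\rho\le P^{-C}$,
\[
\sum_{j\le2}\Big(\|\pr_t^j\beta\|_{\rho',w}+\sup_t\frac{\|\pr_t^j\beta\|_H}{w}\Big)\le\Big(\frac P{\rho-\rho'}\Big)^C\|f\|_{\rho,w}.
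\]
\end{lemma}

\begin{proof}
We average a given right inverse over translations. Take a radial Gevrey diffeomorphism of $B_5$ onto $\R^2$ which is the identity near $\overline B_4$ and sends the radius $\varrho$ to $e^{1/(5-\varrho)}$ for $\varrho$ near $5$. Pull back $\pr_1,\pr_2$ by it. The resulting fields commute, and near $\pr B_5$ they equal $e^{-1/(5-\varrho)}$ times analytic fields. They therefore extend by zero to $G^2$ fields on $D$.

Their flows define, by composition, a strongly continuous action $S_p$ of $\R^2$ on $H$. For small $p$ it acts by translation on $B_4$. Let $S_p$ act on $H^*$ by the inverse transpose. We regard $\cA$ as an operator from $\{\beta\in C^2_tH:\dot\beta(0)=0\}$ to $C_tH^*$, both with the weight $w$.

By \eqref{eq:AD}, $\cA$ is given by a bilinear form $\sum_{j\le2}\int\nabla\chi\cdot\mathsf C_j\nabla\pr_t^j\beta\,da$, whose coefficients are controlled on $\overline B_5$. By a change of variables, $\cA_p=S_p\cA S_{-p}$ has the same form, with coefficients unchanged outside $B_5$. Thus $p\mapsto\cA_p$ is controlled, in operator norm, near $p=0$.

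Let $R_0$ be the right inverse given by the hypothesis. Let $\omega_0$ be a controlled probability density supported in $|p|\le P^{-C}$, and put
\[
R_1=\int\omega_0(p)\,S_pR_0S_{-p}\,dp.
\]
Then $\cA R_1-I=\int\omega_0(p)S_p(\cA_{-p}-\cA)R_0S_{-p}\,dp$ has norm at most $\frac14$ if $C$ is large. Conjugating $R_1$ by $S_p$ merely translates $\omega_0$, so $p\mapsto S_pR_1S_{-p}$ is controlled. Set $R=R_1(\cA R_1)^{-1}$. By (G1) and (G2), $R_p=S_pRS_{-p}$ is controlled near $p=0$.

Now differentiate $S_pRf=R_pS_pf$ at $p=0$. On the right, $S_p$ translates the density $a_2f$. On the left, it translates $\beta$ on $B_4$. The product rule bounds $\sum_\alpha\rho^{|\alpha|}(\alpha!)^{-2}\sup_t\|\pr^\alpha\pr_t^j\beta\|_{H^1(B_4)}/w$ by $P^C\|f\|_{\rho,w}$. The Sobolev embedding costs one more derivative, which is paid for as in (G1). Finally, \eqref{eq:A} shows that $\pr_t(\cL_t\dot\beta)$ is supported in $\overline B_\Lambda$, and $\dot\beta(0)=0$.
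\end{proof}

\section{Adding a Wave}\label{sec:wave}

\begin{proposition}\label{prop:wave}
There is an absolute constant $C_1\ge1$ such that the following holds for all large $P$. Let $(\psi,\Gamma_0)$ be $\Lambda$-admissible on $[0,T]$ with $\Lambda\le\frac9{10}$. Suppose that it has size $P$, admits $w$ with constant $P$, and satisfies $\|\cR\|_{1/P}\le P^{-C_1}w(0)$. Let $(b,\xi,y)$ be a wave at $a_*$, with $y\in C^2$ and $\dot y(0)=0$, such that
\[
P^{-1}\le|b(0)|,|\xi(0)|\le P,\qquad |y|+|\dot y|+|\ddot y|\le Pw,\qquad |\ell y|\le P^{-C_1}w,\qquad \Pi^\sharp\le P^{-1}.
\]
Then there is a $(\Lambda+2/P)$-admissible approximate solution $(\psi^+,\Gamma_0^+)$ on $[0,T]$, of size $P^{C_1}$, such that:
\begin{enumerate}
\item[(i)] $\|\cR^+\|_{P^{-C_1}}\le e^{-P}$;
\item[(ii)] for some measurable $m:D\to[-1,1]$ with $m(a_*)=1$, and all $t$ and $a$,
\[
|M^+-M-m(a)M^\sharp(t)|+|G^+-G-m(a)G^\sharp(t)|\le P^{-1};
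\]
\item[(iii)] at each time $t$, the functions $\psi^+-\psi$, $\pr_t(\psi^+-\psi)$ and $\Gamma^+-\Gamma$ are at most $P^{C_1}w(t)$ in the norm $\|\cdot\|_{P^{-C_1}}$, and the first two obey the same bound in $H$.
\end{enumerate}
\end{proposition}

\begin{proof}
We choose in turn a radius $l$, a parameter $\eps$, and $C_1$. The first two are fixed negative powers of $P$. Exponents appearing before one of these choices do not depend on it.

\medskip
\emph{Step 1: The leading profile.} Multiplying $b$ and $\xi$ by constants and dividing $y$ by their product does not change the increments. At the cost of factors $P^C$, we may thus assume that $\zeta=\xi(0)$ is a unit vector and that $b(0)=V_\phi(a_*)$, where $\phi(a)=\zeta\cdot(a-a_*)$. For other labels put $b=FV_\phi$ and $\xi=F^{-T}\zeta$, and let $\ell_a$ be the corresponding operator \eqref{eq:ell}.

The map $a\mapsto\ell_a$ is controlled in the weighted operator norm. If $R_*$ is the given right inverse of $\ell_{a_*}$, then $R_a=R_*(\ell_aR_*)^{-1}$ is a controlled right inverse of $\ell_a$ for $|a-a_*|\le l$, provided $l$ is small. The function $y_a=y-R_a\ell_ay$ satisfies $\ell_ay_a=0$ and $\dot y_a(0)=0$. It differs from $y$ by at most $P^C(l+P^{-C_1})$ in the weighted $C^2$ norm. Fix $l$ so small that, for $C_1$ large, the increments of $(b,\xi,y_a)$ at $a$ are within $1/(10P)$ of $M^\sharp,G^\sharp,\Pi^\sharp$.

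Take a controlled cut-off $0\le\chi\le1$ supported in $B_l$ with $\chi(a_*)=1$. Take a controlled $2\pi$-periodic function $f(\vt)$ of mean zero with
\begin{equation}\label{eq:profile}
f''(0)=1,\qquad -P^{-1}\big(1+\sup_t|\Pi^\sharp|\big)^{-1}\le f''\le1.
\end{equation}
For $f''$ one can use a narrow bump minus its mean, suitably normalized. Put $\beta_0=\chi(a)\,y_a(t)\,f(\vt)$.

\medskip
\emph{Step 2: The perturbation equations.} We look for the new stream function and circulation in the form $\psi+\dot\beta\circ X^{-1}$ and $(\Gamma_0+g)\circ X^{-1}$, where $g=\gamma-\{\beta,\Gamma_0\}$. Suppose that $\gamma$ and $\cL_t\dot\beta$ are supported in $\overline B_\Lambda$. Composed with $X$, the errors in the two equations \eqref{eq:axi} are
\[
\cE_1=\dot\gamma-\cN_1,\qquad \cE_2=\cA\beta-\cN_2,
\]
where
\[
\cN_1=-\{\dot\beta,g\},\qquad \cN_2=\{2\Gamma_0\gamma+g^2,h\circ X\}-\{\dot\beta,\cL_t\dot\beta\}-\cR.
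\]
Let $k=\eps^{-4}$. We take $\beta$ and $\gamma$ to be functions of $(t,a,\vt)$, to be evaluated at $\vt=k\phi(a)$. Thus $\nabla$ acts as $\nabla_a+k\zeta\pr_\vt$. Let $\av\cdot$ be the mean in $\vt$, and let a subscript or superscript $0$ on an operator mean that $\vt$ is frozen. Then
\begin{align}
\{f_1,f_2\}&=\{f_1,f_2\}_0+k\big(\pr_\vt f_1\,\{\phi,f_2\}_0-\pr_\vt f_2\,\{\phi,f_1\}_0\big),\label{eq:br}\\
\av{\{f_1,f_2\}}&=\av{\{f_1,f_2\}_0}+k\{\phi,\av{f_2\,\pr_\vt f_1}\}_0,\label{eq:brmean}\\
\cA&=k^2\ell_a\pr_\vt^2+k\cA^1\pr_\vt+\cA^0.\notag
\end{align}
The last line follows from \eqref{eq:AD}. The operator $\cA^1$ has controlled coefficients, and has order one in $a$ and two in $t$. We write
\[
\beta=\eps^8\tilde\beta+\eps^6\bar\beta,\qquad \gamma=\eps^5\tilde\gamma+\eps^7\bar\gamma.
\]
Here $\tilde\beta,\tilde\gamma$ have mean zero and are supported in $\supp\chi$, while $\bar\beta,\bar\gamma$ are independent of $\vt$. Let $\mathbf U=(\tilde\beta,\bar\beta,\tilde\gamma,\bar\gamma)$.

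In this step $O(\eps^j)$ denotes $\eps^j$ times a polynomial of degree at most two in boundedly many derivatives of $\mathbf U$, or a $\vt$-mean of one, with coefficients controlled uniformly in $\eps$. We have $\beta=O(\eps^6)$, $\pr_\vt\beta=O(\eps^8)$, and
\begin{equation}\label{eq:lead}
g=-\eps^4\,\pr_\vt\tilde\beta\,\{\phi,\Gamma_0\}+O(\eps^5),\qquad \cL_t\dot\beta=|b|^2\pr_\vt^2\pr_t\tilde\beta+O(\eps^4).
\end{equation}
By \eqref{eq:br} and \eqref{eq:brmean},
\[
\cN_1=O(\eps^6),\qquad\av{\cN_1}=O(\eps^8),\qquad \cN_2+\cR=O(\eps),\qquad\av{\cN_2}+\cR=O(\eps^7).
\]
Only the last bound needs comment. The first term of $\cN_2$ has mean $\{2\eps^7\Gamma_0\bar\gamma+\av{g^2},h\circ X\}=O(\eps^7)$. For the second term we use \eqref{eq:brmean}. We have $\av{\{\dot\beta,\cL_t\dot\beta\}_0}=O(\eps^8)$, because $\av{\cL_t\dot\beta}=O(\eps^6)$. We also have $k\av{\cL_t\dot\beta\,\pr_\vt\dot\beta}=O(\eps^8)$, because $\av{\pr_\vt^2\pr_t\tilde\beta\;\pr_\vt\pr_t\tilde\beta}=0$.

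\medskip
\emph{Step 3: A finite iteration.} The errors $\cE_1,\cE_2$ would vanish at a solution of
\begin{align*}
\tilde\beta&=\beta_0+R_a\pr_\vt^{-2}\big[\cN_2-\av{\cN_2}-\eps^4\cA^1\pr_\vt\tilde\beta-\eps^8\cA^0\tilde\beta\big], &
\bar\beta&=\eps^{-6}R\av{\cN_2},\\
\tilde\gamma&=\eps^{-5}\int_0^t\big(\cN_1-\av{\cN_1}\big), &
\bar\gamma&=\eps^{-7}\int_0^t\av{\cN_1}.
\end{align*}
The right sides preserve the support conditions and the condition $\dot\beta(0)=0$, by Lemma \ref{lem:gevrey}. They involve at most two time derivatives of $\beta$ and none of $\gamma$. Let $\|\mathbf U\|_\rho$ be the sum of the norms $\|\cdot\|_{\rho,w}$ of $\tilde\beta,\bar\beta$ with two time derivatives and of $\tilde\gamma,\bar\gamma$ with one, plus the weighted $C^2_tH$ norm of $\bar\beta$. Products and time integrals respect the weight, since $w\le1$ is non-decreasing.

We will take $C_1$ so large that $P^{-C_1}\le\eps^7$. Then, by Step 2, the system reads
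\[
\mathbf U=\mathbf U_0+\eps\,\mathcal T(\mathbf U),\qquad \mathbf U_0=(\beta_0,0,0,0).
\]
Here $\mathcal T$ is a polynomial map of degree two. Its constant, linear and bilinear parts are bounded from radius $\rho$ to radius $\rho'$ by $(P/(\rho-\rho'))^C$, for $\rho'<\rho\le\rho_0=P^{-C}$, uniformly in $\eps$. Also $\|\mathbf U_0\|_{\rho_0}\le P^C$.

Let $n=\lceil2P\rceil$ and $\rho_j=\rho_0\big(1-j/(2n+2)\big)$, and define $\mathbf U_{j+1}=\mathbf U_0+\eps\mathcal T(\mathbf U_j)$ for $j\le n$. Each step loses $P^{-C}$ in radius. If $\eps$ is a sufficiently large negative power of $P$, induction gives
\[
\|\mathbf U_j-\mathbf U_0\|_{\rho_j}\le\eps P^C\le1,\qquad \|\mathbf U_{j+1}-\mathbf U_j\|_{\rho_{j+1}}\le3^{-j}.
\]
We take $\mathbf U=\mathbf U_n$. Its errors are
\[
\cE_1=\pr_t(\gamma_n-\gamma_{n+1}),\qquad \cE_2=\ell_a\pr_\vt^2(\tilde\beta_n-\tilde\beta_{n+1})+\eps^6\cA^0(\bar\beta_n-\bar\beta_{n+1}).
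\]
Hence $\|\cE_1\|_{\rho_0/4,w}+\|\cE_2\|_{\rho_0/4,w}\le P^C3^{-n}\le e^{-2P}$.

\medskip
\emph{Step 4: The new solution.} Evaluating at $\vt=k\phi(a)$, set
\[
\psi^+=\psi+\dot\beta\circ X^{-1},\qquad \Gamma_0^+=\Gamma_0+g(0).
\]
The new flow is $X^+=X\circ\Phi$, where $\Phi$ is the flow of $V_\varphi$ and $\varphi=(\kappa\circ X)\dot\beta$. It is the restriction to the invariant graph $\vt=k\phi(a)$ of the flow $\hat\Phi$ of the following field in the variables $(a,\vt)$:
\[
W=\big(V^0_\varphi+k\,\pr_\vt\varphi\,V_\phi,\ k\,\zeta\cdot V^0_\varphi\big).
\]
We have $\|W\|_{P^{-C}}\le\eps^2P^C$. For $\eps$ small, (G3) gives the same bound for $\hat\Phi-\mathrm{id}$.

The velocity gradient and the scaled gradient of the squared circulation, composed with $X$, have profiles
\begin{align*}
M+\nabla(FV_\varphi)F^{-1}&=M+\pr_\vt^2\pr_t\tilde\beta\;b\otimes\xi+O(\eps P^C),\\
X_2^{-3}F^{-T}\nabla(\Gamma_0+g)^2&=G-\pr_\vt^2\tilde\beta\,(b\cdot G)\,\xi+O(\eps P^C),
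\end{align*}
where we used \eqref{eq:lead}. The first expansion also holds after one time derivative. We may replace $\tilde\beta$ by $\beta_0$ with the same error. Composing with $\hat\Phi$ changes these profiles, and the time derivative of the first, by $O(\eps^2P^C)$. The first composition is $M^+$. The second is $G^+$ up to $O(e^{-P})$, because
\begin{equation}\label{eq:transport}
(\Gamma_0+g)\circ\Phi=\Gamma_0^++\int_0^t\cE_1\circ\Phi.
\end{equation}
Put $m(a)=\chi(a)f''(k\phi(a))$, and fix $\eps$ small enough for all of the above. By Step 1 we obtain (ii), as well as $|\Pi^+-\Pi-m\Pi^\sharp|\le1/P$. By \eqref{eq:profile} and the hypothesis on $\Pi^\sharp$, we have $m\Pi^\sharp\le1/P$. So $\Pi^+\le\Lambda+2/P$.

The other admissibility conditions follow from $|v^+-v|+|\Phi-\mathrm{id}|\le1/P$, from $Q^+=(Q+\cL_t\dot\beta)\circ\Phi$, and from $m=0$ outside $B_l$. The new residual is
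\[
\cR^+=\cE_2\circ\Phi+\big\{((\Gamma_0+g)\circ\Phi)^2-(\Gamma_0^+)^2,\,h\circ X^+\big\}.
\]
Substituting $\vt=k\phi(a)$ reduces Gevrey radii by a factor $Ck=P^C$. The size bound, (i) and (iii) now follow from Step 3, \eqref{eq:transport} and (G2), once $C_1$ is large.
\end{proof}

\section{Proof of Blow-Up}\label{sec:blowup}

Let $C_2\ge10$ be a large absolute integer, specified in the next proof. We may take $C_1$ to be an integer, and we set $N=(C_1C_2)^3$.

\begin{definition}
A \emph{stage of level $K$} is a $\Lambda$-admissible approximate solution on $[0,T]$ of size $K$, together with a number $\nu$, such that the following hold with $E=K^{1/(30N)}$. First, $E/T\le\nu\le K$ and $\|\cR\|_{1/K}\le e^{-E}$. Second, for some measurable $m:D\to[-1,1]$ with $m(a_*)=1$,
\begin{equation}\label{eq:window}
\nu^{-1}|M|+|\nu^{-2}G+\sigma^{-2}m(a)e_2|\le E^{-10}
\end{equation}
for all $a$ and all $t$ in the \emph{window} $[T-E/\nu,T]$.
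\end{definition}

\subsection{The inductive step}

\begin{proposition}\label{prop:step}
Let $K$ be large. Given a stage of level $K$ with $\Lambda\le\frac34$, there is a stage of level $K^N$, with $\Lambda^+=\Lambda+1/K$, $\nu^+=\sqrt K\nu$ and $E^+=K^{1/30}$, such that:
\begin{enumerate}
\item[(a)] its window is contained in $[T-2C_*/\nu,T]$;
\item[(b)] for $t\le T-E/(2\nu)$, the differences in Proposition \ref{prop:wave}(iii) between the two stages are at most $e^{-E/5}$, in $\|\cdot\|_{K^{-N}}$ and in $H$ respectively;
\item[(c)] $|G^+(t,a_*)|\ge\nu^2/C$ for $T-E/\nu\le t\le T^+$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\tau=\nu(t-T)$, let $w$ be given by \eqref{eq:w}, and let
\[
P_1=K^{C_2},\qquad P_{j+1}=P_j^{C_1C_2},\qquad\text{so that}\quad P_3^{C_1}=K^N.
\]
Note that $e^{-E}$ is smaller than any fixed power of $K$ when $K$ is large.

\medskip
\emph{Step 1: Adding three waves.} We apply Proposition \ref{prop:ode} with $\delta=K^{-2}$ to the values of $(\nu^{-1}M,\nu^{-2}G)$ at $a_*$. Each wave it provides is added by Proposition \ref{prop:wave}, with $P=P_j$, and the result supplies the pair on which the next wave is chosen.

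Before adding a wave, we extend $b,\xi$ to $[0,T]$ by their equations. We multiply $y$ by a cut-off which vanishes for $\tau\le-E+\frac12$ and equals $1$ for $\tau\ge-E+1$. The third amplitude is also multiplied by the constant $S\in(0,CK]$ for which, in the original time units,
\begin{equation}\label{eq:S}
G^\sharp\cdot e_2=-\sigma^{-2}K\nu^2\qquad\text{at }\tau=\tau_*.
\end{equation}

Let us check the hypotheses of Proposition \ref{prop:wave}. By \eqref{eq:window}, Proposition \ref{prop:ode}(a) and Proposition \ref{prop:wave}(ii), each of the three backgrounds satisfies \eqref{eq:almost} with an absolute $C_0$. Their sizes are $K$, $P_1^{C_1}$ and $P_2^{C_1}$. We fix $C_2$ so large that Lemma \ref{lem:weight} gives the weight $w$ with constant $P_j$, and that $P_j^{-1}\le|b(0)|,|\xi(0)|\le P_j$. The residuals are at most $e^{-E}\le P_j^{-C_1}w(0)$, since $w(0)=e^{-E/4}$. Next,
\[
|y|+|\dot y|+|\ddot y|\le CK\nu^2e^{0.9\tau}\le P_jw.
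\]
Where the cut-off is not constant, $\ell y$ and $\Pi^\sharp$ are $O(K^3e^{-0.9E})$. Elsewhere $\ell y=0$ and $\Pi^\sharp\le0$. Finally, the cut-off and the error $1/P_j$ change the first two increments by less than $\delta$, as Proposition \ref{prop:ode} requires.

We obtain an approximate solution of size $K^N$, with residual at most $e^{-P_3}\le e^{-E^+}$, which is $(\Lambda+1/K)$-admissible. Let $T^+$ be the time corresponding to $\tau_*$, and restrict to $[0,T^+]$. Property (b) holds because $3K^Ne^{-E/4}\le e^{-E/5}$. For (c), note that the third wave has $b\cdot G^\sharp=0$ and $|b\cdot G|\ge\nu^2/C_*$, while $|b|\le C_*$.

\medskip
\emph{Step 2: The new window.} It corresponds to $\tau_*-\tau_0\le\tau\le\tau_*$, where
\[
\tau_0=E^+/\sqrt K=K^{-7/15}.
\]
This gives (a). We measure time by $\tau$ and consider the third wave before multiplication by $S$. At $\tau_*$ we have $|y'|+|b_2|\le C_*EK^{-2}\le\tau_0^2$. The derivatives of $b$, $\xi$ and $y$ are bounded. So is that of $b\cdot G$, because $X_2^3\,b\cdot G$ is constant along the trajectory and $X_2'/X_2=-\tr M$.

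On the new window we therefore have $b_2=O(\tau_0)$. Hence $\xi_1=O(\tau_0)$ and, by \eqref{eq:ell}, $y'=O(\tau_0^2)$. Together with \eqref{eq:S}, this gives, for the wave actually added and in the original units,
\[
|M^\sharp|\le CK\nu\tau_0^2,\qquad |G^\sharp+\sigma^{-2}K\nu^2e_2|\le CK\nu^2\tau_0.
\]
The background of the third wave has $|M|\le C\nu$ and $|G|\le C\nu^2$ at all labels. Let $m^+$ be the function given by Proposition \ref{prop:wave}(ii) for the third wave. Then the left side of \eqref{eq:window} for the new solution is at most
\[
C\big(K^{-1/2}+K^{1/2}\tau_0^2+\tau_0\big)\le CK^{-13/30}\le K^{-1/3}=(E^+)^{-10}.\qedhere
\]
\end{proof}

\subsection{The first stage}

\begin{lemma}\label{lem:base}
There are stages of arbitrarily large level with $\Lambda\le\frac35$.
\end{lemma}

\begin{proof}
Fix a small $\Gamma_0\in G^2$ supported in $B_{1/4}$ with $\pr_1\Gamma_0^2(a_*)\ne0$. Consider the formal power series in $t$ which solves \eqref{eq:axi} with data $(0,\Gamma_0)$. By induction, the coefficients of $\Gamma$ and $q$ are of class $G^2$ and supported in $\supp\Gamma_0$. Those of $\psi$ lie in $H$, and are of class $G^2$ in $D$ by interior elliptic regularity \cite{Ro}. Let $\psi$ be the truncation of the series at degree $n_0=3C_1C_2$.

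At $t=0$ we have $v=0$ and $M=0$, and $\Pi$ is quadratic in $\Gamma_0$. So on a fixed short interval, $(\psi,\Gamma_0)$ is a $\frac12$-admissible approximate solution of fixed size. Its residual is $O(t^{n_0})$ in a fixed norm $\|\cdot\|_\rho$.

For large $K$ put $\nu=\sqrt K$, $E=K^{1/30}$, $T=E/\nu=K^{-7/15}$ and $P=K^{C_2}$. On $[0,T]$ the residual is at most $P^{-C_1}$, and the weight $1$ is admitted by Lemma \ref{lem:endpoint}. Take the exact wave with $b(0)=e_1$, $\xi(0)=\pm e_2$ and $\dot y(0)=0$. Choose the sign so that $(b\cdot G)\xi_2>0$ at $t=0$, and choose $y(0)>0$ so that $G^\sharp(0)=-\sigma^{-2}Ke_2$.

On $[0,T]$ we have $b_2=O(T)$ and $\dot y=O(KT^2)$. Hence $\Pi^\sharp\le0$ by \eqref{eq:sign}, and
\[
|M^\sharp|\le CKT^2,\qquad |G^\sharp+\sigma^{-2}Ke_2|\le CKT.
\]
Apply Proposition \ref{prop:wave} with $w=1$. The computation at the end of the previous proof gives \eqref{eq:window} on $[0,T]$. The result is a stage of level $K^N$.
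\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Start from Lemma \ref{lem:base} with a large level $K_0$ and iterate Proposition \ref{prop:step}. This is possible because $\sum_nK_n^{-1}<\frac1{10}$. We obtain stages $(\psi_n,\Gamma_n)$ of levels $K_n$, where $\Gamma_n$ denotes the Eulerian circulation, and
\[
K_{n+1}=K_n^N=E_n^{30N^2}.
\]
The windows are nested and their lengths $E_n/\nu_n$ tend to zero. They shrink to a time $T_*$ with $T_n-2C_*/\nu_n\le T_*\le T_n$. In particular, the midpoints $t_n=T_n-E_n/(2\nu_n)$ are positive and increase to $T_*$.

\emph{Convergence.} By Proposition \ref{prop:step}(b), on $[0,t_n]\times B_4$,
\[
|\pr^\alpha(\Gamma_{n+1}-\Gamma_n)|\le(\alpha!)^2E_n^{30N^2|\alpha|}e^{-E_n/5}\le C^{|\alpha|+1}(|\alpha|!)^{s}\,e^{-E_n/10},\qquad s=2+30N^2.
\]
Here we used $E^j\le10^jj!\,e^{E/10}$ with $j=30N^2|\alpha|$. The same bound holds for $\psi_n$ and $\pr_t\psi_n$, whose differences are also summable in $H$. So on compact subintervals of $[0,T_*)$ the stages converge, in $G^s(B_4)$ and in $C^1_tH$, to a pair $(\psi,\Gamma)$.

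The functions $\Gamma$ and $\cL\psi$ are supported in $\overline B_2$, we have $\psi(0)=0$, and $\Gamma(0)\in G^s$. The residuals tend to zero uniformly, so $(\psi,\Gamma)$ solves \eqref{eq:axi}. Smoothness in time follows from the equations. This proves (i) and (ii).

\emph{Blow-up.} Let $I_n=[T_n-E_n/\nu_n,\,t_{n+1}]$. On $I_n$, the bound above gives $|\nabla(\Gamma-\Gamma_{n+1})|\le C$. The functions $\Gamma_n$ are uniformly bounded, since they are transported and their initial values converge. Proposition \ref{prop:step}(c) therefore gives, for large $n$,
\[
\|\nabla\Gamma(t)\|_{L^\infty}\ge c\,\nu_n^2\qquad(t\in I_n),
\]
with $c>0$ independent of $n$. The intervals $I_n$ cover a left neighborhood of $T_*$, and $|I_n|\ge E_n/(2\nu_n)$. Hence $\|\nabla\Gamma(t)\|_{L^\infty}\to\infty$ as $t\to T_*$, and
\[
\int_{I_n}\|\nabla\Gamma\|_{L^\infty}^{1/2}\,dt\ge\tfrac12\sqrt c\,E_n\longrightarrow\infty.
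\]
Finally, $|\omega|\ge|\nabla\Gamma|/r$, $u^\theta=\Gamma/r$, and $r$ is bounded above and below on $\overline B_2$. This proves (iii).
\end{proof}

\section{Further Questions}\label{sec:further}

The natural strengthening of Theorem \ref{thm:main} is blow-up in $G^s$ for every $s>1$ and, without compact support, for real-analytic data. We have not proved this. The following heuristic suggests that another mechanism is needed. Since $X_2^3\,b\cdot G$ is conserved, the frozen-coefficient growth rate in \eqref{eq:ell} is at most of order $(k/k(t))^{1/2}$, where $k$ is the initial frequency of the wave and $k(t)$ is its current frequency. A short wave should then gain no more than $e^{C\sqrt k}$, which cannot compensate for the initial size $e^{-k^{1/s}}$ when $s<2$. Do axi-symmetric solutions on $\R^3$ with compactly supported $G^s$ data blow up for some $s<2$?

\begin{thebibliography}{99}
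\bibitem{AB} L. Alp\"oge and T. Buckmaster, \emph{Blowup for the Boussinesq equations with smooth forcing} and \emph{Blowup for the Euler equations with smooth forcing}, preprints (2026).
\bibitem{ABC} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu, \emph{Finite-time singularity formation for the three-dimensional Euler equations}, arXiv:2611.26772.
\bibitem{BCH} J. Bang, A. Cheskidov and H. Hou, \emph{Interior blow-up of smooth axisymmetric Euler flows in a cylinder}, arXiv:2612.15260.
\bibitem{BKM} J. T. Beale, T. Kato and A. Majda, \emph{Remarks on the breakdown of smooth solutions for the 3-D Euler equations}, Comm. Math. Phys. 94 (1984), 61--66.
\bibitem{Br} Y. Brenier, \emph{The least action principle and the related concept of generalized flows for incompressible perfect fluids}, J. Amer. Math. Soc. 2 (1989), 225--255.
\bibitem{CH} J. Chen and T. Y. Hou, \emph{Stable nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data I, II}, arXiv:2210.07191, arXiv:2305.05660.
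\bibitem{CHX} X. Chen, H. Hou and H. Xiang, preprint (2026) on blow-up for the unforced Boussinesq equations on $\mathbb T^2$, as described in \cite{SWZ,BCH}.
\bibitem{CM} D. C\'ordoba and L. Mart\'inez-Zoroa, \emph{Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,\frac12-\epsilon}\cap L^2$ force}, arXiv:2309.08495.
\bibitem{CMZ} D. C\'ordoba, L. Mart\'inez-Zoroa and F. Zheng, \emph{Finite time singularities to the 3D incompressible Euler equations for solutions in $C^\infty(\R^3\setminus\{0\})\cap C^{1,\alpha}\cap L^2$}, Ann. PDE 11 (2025), 19.
\bibitem{CC} A. D. D. Craik and W. O. Criminale, \emph{Evolution of wavelike disturbances in shear flows: a class of exact solutions of the Navier--Stokes equations}, Proc. Roy. Soc. London A 406 (1986), 13--26.
\bibitem{E} T. M. Elgindi, \emph{Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$}, Ann. of Math. 194 (2021), 647--727.
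\bibitem{EJ} T. M. Elgindi and I.-J. Jeong, \emph{Finite-time singularity formation for strong solutions to the axi-symmetric 3D Euler equations}, arXiv:1802.09936.
\bibitem{EP} T. M. Elgindi and F. Pasqualotto, \emph{From instability to singularity formation in incompressible fluids}, arXiv:2310.19780.
\bibitem{K1} H. Komatsu, \emph{The implicit function theorem for ultradifferentiable mappings}, Proc. Japan Acad. Ser. A 55 (1979), 69--72.
\bibitem{K2} H. Komatsu, \emph{Ultradifferentiability of solutions of ordinary differential equations}, Proc. Japan Acad. Ser. A 56 (1980), 137--142.
\bibitem{LR} Z. Lei and X. Ren, \emph{Finite-time blowup of Navier--Stokes with Gevrey forcing}, arXiv:2612.23519.
\bibitem{LH} A. Lifschitz and E. Hameiri, \emph{Local stability conditions in fluid dynamics}, Phys. Fluids A 3 (1991), 2644--2651.
\bibitem{Ne} A. I. Neishtadt, \emph{The separation of motions in systems with rapidly rotating phase}, J. Appl. Math. Mech. 48 (1984), 133--139.
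\bibitem{OA} OpenAI, \emph{Finite time blowup for the Euler equation}, preprint (2026).
\bibitem{Ro} L. Rodino, \emph{Linear Partial Differential Operators in Gevrey Spaces}, World Scientific, 1993.
\bibitem{SWZZ} F. Shao, D. Wei, P. Zhang and Z. Zhang, \emph{Self-similar blow-up solutions of $d$-dimensional incompressible Euler equations with $C^{1,(1-2/d)-}$ velocity}, arXiv:2605.19716.
\bibitem{SWZ} F. Shao, D. Wei and Z. Zhang, \emph{Finite-time blow-up for axisymmetric Euler equations with swirl}, arXiv:2612.10322.
\bibitem{Sh} S. Shkoller, \emph{Incompressible Euler blowup below the $C^{1,\frac13}$ threshold}, arXiv:2603.10945.
\bibitem{Z} F. Zheng, \emph{Finite-time blowup of the Euler equation without forcing}, arXiv:2610.02509.
\end{thebibliography}

\end{document}
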